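# Bond disorder roughens the three-dimensional Ising interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huse and Henley predicted in 1985 that arbitrarily weak bond disorder makes the domain wall of the three-dimensional Ising ferromagnet rough. We prove this. In a cylinder of width $L$, the height of the Dobrushin interface above a typical point is at least of order $\sqrt{\log L}$. The result holds at zero temperature for every non-atomic coupling law with finite mean, and at all sufficiently low temperatures for a class of smooth laws. The same method improves the quantitative Aizenman–Wehr bound for general finite-range planar systems from $(\log\log L)^{-1/4}$ to the optimal $(\log L)^{-3/4}$.

## 1. Results and previous work

### The model

Write vertices of $\mathbb Z^3$ as $y=(x,z)\in\mathbb Z^2\times\mathbb Z$. Let $\Lambda=\{1,\dots,L\}^2$, and let $E$ be the set of edges meeting the cylinder $\Lambda\times\mathbb Z$. The edge $\{y,y+\mathbf e_i\}$ is *based* at $y=(x,z)$ and has *height* $z$. For a finite interval $I\subset\mathbb Z$, let $E_{x,I}$ be the set of $3|I|$ edges based in $\{x\}\times I$, and let $E_I=\bigcup_{x\in\Lambda}E_{x,I}$.

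The couplings $J_e\ge0$ are i.i.d. with law $\nu$. For $\sigma:\mathbb Z^3\to\{\pm1\}$, let $\omega(\sigma)\subset E$ be the set of edges whose endpoints disagree. The energy is
$$H(\sigma)=J(\omega(\sigma)):=\sum_{e\in\omega(\sigma)}J_e .$$
We make one of two assumptions on $\nu$ and the inverse temperature $\beta$.

- **(Z)** $\beta=\infty$, and $\nu$ has no atoms and has finite mean.
- **(P)** $J_e=f(g_e)$ with $g_e$ standard Gaussian. Here $f:\mathbb R\to[a,b]\subset(0,\infty)$ is $C^2$, $f'>0$, and $f',f''$ are bounded. Also $\beta_0/a\le\beta<\infty$, where $\beta_0$ is a large absolute constant.

Both allow the uniform law on $[1,1+\delta]$, for any $\delta>0$.

Let $\rho^h(x,z)$ equal $+1$ for $z>h$ and $-1$ otherwise. Let $\mu^h$ be the Gibbs measure in the cylinder with boundary condition $\rho^h$. Under (P) it is unique, because the cylinder is a one-dimensional system with bounded interactions. Under (Z) it is the point mass at the minimizer of $H$ among finite modifications of $\rho^h$ in the cylinder; see Lemma 3. This minimizer is a minimal cut in the sense of first-passage percolation.

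Two edges are *adjacent* if their closed dual plaquettes intersect. Let $\mathcal B$ be the ring of $4L+4$ vertical edges of height $0$ just outside the cylinder. The *interface* $\Gamma$ of a sample $\sigma$ from $\mu^0$ is the set of edges of $\omega(\sigma)$ connected to $\mathcal B$ within $\omega(\sigma)\cup\mathcal B$.

**Theorem 1.** Assume (Z) or (P). For every $\varepsilon>0$ there are $c>0$ and $L_0$, depending only on $\varepsilon$ and $\nu$, such that for all $L\ge L_0$ and every interval $I$ with $|I|\le c\sqrt{\log L}$,
$$\frac1{L^2}\sum_{x\in\Lambda}\mathbb E\,\mu^0(\Gamma\cap E_{x,I}\ne\emptyset)\le\varepsilon .$$

### Previous work

Without disorder, the interface is rigid at low temperature (Dobrushin [Do]). Roughness with disorder was predicted in [HH].

Bassan, Gilboa and Peled [BGP, Question 1.6] ask whether the ground-state interface is localized, in the following sense. For each $\varepsilon>0$, is there a finite set $\Delta$ on which the ground state is constant with probability less than $\varepsilon$, uniformly over all finite bases of the cylinder? They prove that the answer is yes in dimensions at least four, for concentrated $\nu$. In dimension two the answer is no [AH, DEP].

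To my knowledge, no delocalization result was known in dimension three. The closest results concern other models:

- Bovier and Külske [BK] rule out covariant metastates for the solid-on-solid approximation at positive temperature, without a rate.
- Dario, Harel and Peled [DHP1] treat the integer-valued Gaussian free field with disorder that is linear in the height.
- Dembin, Elboim, Hadas and Peled [DEHP] obtain power laws for real-valued surfaces with quadratic energy.
- Dembin and Garban [DG] prove superconcentration for minimal cuts that are not anchored at the boundary.

Theorem 1 answers the question of [BGP] negatively in dimension three. Indeed, let $\Delta\subset[-k,k]^3$, and let $x$ be at distance more than $k$ from $\Lambda^c$. If the ground state is not constant on $(x,0)+\Delta$, then $\Gamma$ meets $E_{x',[-k,k]}$ for some $x'$ with $|x'-x|_\infty\le k$. The probability of this, averaged over $x$, tends to zero. So along suitable translates of $\Lambda$, the ground state is constant on $\Delta$ with probability tending to one.

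Theorem 1 concerns a typical column rather than a prescribed one. It also does not reach the numerically predicted height $L^{0.41\ldots}$ [Mi].

### A second application

Consider spins on $\mathbb Z^2$ taking values in an arbitrary probability space, with formal Hamiltonian
$$\sum_x\big(H_x(\sigma)-\lambda\,\eta_x\cdot O_x(\sigma)\big).$$
The $\eta_x$ are independent standard Gaussian vectors in $\mathbb R^q$. The measurable functions $H_x\in[-1,1]$ and $O_x\in[-1,1]^q$ depend only on the spins in the sup-norm ball of radius $\varrho$ about $x$. No monotonicity or translation invariance is assumed. Let $\mu_\Lambda^\tau$ be the Gibbs measure with boundary condition $\tau$.

**Theorem 2.** There is $C=C(\varrho,q)$ such that for all $0<\beta<\infty$, $\lambda>0$, $L\ge2$ and $i\le q$,
$$\mathbb E\sup_{\tau,\tau'}\Big|\frac1{L^2}\sum_{x\in\Lambda}\big(\mu^\tau_\Lambda(O_{x,i})-\mu_\Lambda^{\tau'}(O_{x,i})\big)\Big|\le\frac{C(1+\lambda^{-1})}{(\log L)^{3/4}} .$$
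For a finite spin space this also holds at $\beta=\infty$, with the supremum taken over all ground states.

This quantifies the theorem of Aizenman and Wehr [AW]. The best previous general rate was $(\log\log L)^{-1/4}$, proved in [DHP2] for a somewhat wider class of base Hamiltonians. The exponent $3/4$ had been obtained using monotonicity, for the random-field Ising model [DW] and the random-bond FK model [SS].

For the random-field Potts model with small $\lambda$, Theorem 2 shows that colour densities forget the boundary condition at scale $\exp(O(\lambda^{-4/3}))$. This is the spatially averaged form of the upper bound conjectured by Ding and Wirth [DW].

As a bound uniform over the class, Theorem 2 is optimal. By [DW, Theorem 1.1], the zero-temperature Ising model with random field of strength $t=c(\log L)^{-3/4}$ has boundary influence at least $1/2$ at distance $L$. For this model, with $\lambda=1$ and $O_x=t\sigma_x$, monotonicity in the domain makes the left side at least $t$.

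### Method

Our argument resembles that of [DHP1, §6.2]. There one shifts the surface by an integer-valued function and uses Jensen's inequality to get a bound valid for every disorder. One then tests the bound with a shift built from the disorder. In two dimensions, each of the $\log L$ scales contributes equally.

Our disorder is not linear in the height, and our argument differs in two ways.

1. In place of a shift on a set $D$, we switch inside $D$ between two boundary heights (Section 3). Comparing shifted interfaces goes back to [BK].
2. We sample $D$ first, and then alter the disorder to favour $D$ *without changing its law* (Section 4). All Gibbs states are thereby evaluated in a disorder independent of $D$.

The shape of $D$ follows the constructions of Leighton–Shor [LS] and Ding–Wirth [DW]. The second step is in the spirit of quiet planting [KZ].

## 2. Preliminaries

We use the following standard facts for finite ferromagnets [FV, Chapter 3], and their limits in the cylinder. The Gibbs measure is stochastically increasing in the boundary condition (FKG). The correlation $\langle\sigma_y\sigma_{y'}\rangle$ is largest for the plus boundary condition, and for that condition it is nondecreasing in the couplings (Griffiths).

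A set of edges of $\mathbb Z^3$ is a disagreement set exactly when it contains an even number of sides of every unit square. The sides of a square are pairwise adjacent. Hence any component of $\omega(\sigma)$ not attached to $\mathcal B$ can be erased by flipping spins in the cylinder. Under (P) all components are almost surely finite, since there are arbitrarily high and low slabs without disagreements.

Let $\mathcal G$ be the set of possible finite interfaces. Each $G\in\mathcal G$ equals $\omega(\sigma^G)$ for a finite modification $\sigma^G$ of $\rho^0$, so $|G|\ge L^2$. Since $G\cup\mathcal B$ is connected, at most $C_0^n$ members of $\mathcal G$ have size $n$, for an absolute constant $C_0$.

**Lemma 3.** Under (Z), the ground state exists and is unique almost surely. Under (Z) or (P):

(a) $\mathbb E\mu^0(|\Gamma|)\le C_*L^2$, with $C_*=C_*(\nu)$.

(b) For each $\varepsilon>0$ there is $\kappa\in(0,\frac12]$ such that, for large $L$ and every Borel set $S$ with $\nu(S)\le\kappa$,
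$$\mathbb E\mu^0\big(\#\{e\in\Gamma:J_e\in S\}\big)\le\varepsilon L^2.$$

*Proof.* For $\delta\in(0,1)$ put
$$Y=\sup_{G\in\mathcal G}\big(\#\{e\in G:J_e\in S\}-\delta|G|\big)^+.$$
If $\nu(S)$ is small in terms of $\delta$, a union bound gives
$$\mathbb EY\le\sum_n n\,(2C_0\,\nu(S)^\delta)^n\le2. \tag{1}$$
So (b) follows from (a), on taking $\delta$ small.

Under (Z), apply (1) with $\delta=1/2$ and $S=[0,\theta_0]$ for a small $\theta_0>0$. Then $J(G)\ge\theta_0(|G|/2-Y)$ for all $G$. Erasing components lowers the energy, so a minimizer exists and satisfies $\omega=\Gamma$. It is unique because $\nu$ has no atoms. Comparison with the flat interface gives $\mathbb EJ(\Gamma)\le L^2\,\mathbb EJ_e$, and (a) follows.

Under (P), multiplying $\sigma$ by $\sigma^G\rho^0$ shows that $\mu^0(\Gamma=G)\le e^{-\beta(a|G|-bL^2)}$. Summing over $|G|\ge2bL^2/a$ gives (a). ∎

By (a) and the pigeonhole principle, for every interval $I$ with $|I|=r$ and every integer $T\ge1$ there is $K\in\{r,2r,\dots,Tr\}$ with
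$$\mathbb E\mu^0(|\Gamma\cap E_{I-K}|)\le C_*L^2/T. \tag{2}$$

## 3. A quenched comparison inequality

Fix $I$ and an integer $K\ge1$. The measures $\mu^h$ decrease stochastically in $h$. Under (Z), this follows from uniqueness and the inequality
$$H(\sigma\vee\sigma')+H(\sigma\wedge\sigma')\le H(\sigma)+H(\sigma').$$
Define
$$u_e^h=\mu^h(e\in\omega),\qquad d(y)=\tfrac12\big(\mu^0(\sigma_y)-\mu^K(\sigma_y)\big),\qquad d_{\{y,y'\}}=d(y)+d(y').$$
Thus $d(y)$ is the probability of disagreement at $y$ in a monotone coupling of $\mu^0$ and $\mu^K$.

For $D\subset\Lambda$, let $\partial D$ be its edge boundary in $\mathbb Z^2$, and let $\partial D\times\mathbb Z$ be the corresponding set of horizontal edges of $\mathbb Z^3$. For deterministic $D$,
$$\mathbb E\sum_{e\in\partial D\times\mathbb Z}(1+J_e)\,d_e\le2K(1+\mathbb EJ_e)\,|\partial D|. \tag{3}$$
To see this, translate the term at height $z$ to height $0$. This replaces $(\mu^0,\mu^K)$ by $(\mu^{-z},\mu^{K-z})$. Then use the telescoping bound
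$$\sum_h\tfrac12\big(\mu^h(\sigma_y)-\mu^{h+K}(\sigma_y)\big)\le K.$$
The same argument gives $\mathbb E\sum_z d(x,z)\le K$ for every $x$.

Under (Z), let $F(J)$ be the infimum of the energy with boundary condition $\rho^K$. Under (P), let $J^*$ equal $a$ on $E_I$ and $J$ elsewhere, and set
$$F(J)=-\beta^{-1}\log\mu^K_{J^*}\big(e^{-\beta(J-J^*)(\omega)}\big).$$
In both cases $F$ is integrable.

**Lemma 4.** Almost surely, for all $D\subset\Lambda$ and all $J'=J+v\ge0$ with $v$ supported in $E_I$,
$$F(J')-F(J)\le\sum_{x\in D}\sum_{e\in E_{x,I}}v_eu_e^0+\sum_{x\in\Lambda\setminus D}\sum_{e\in E_{x,I}}v_eu^K_e+2\sum_{e\in\partial D\times\mathbb Z}(J_e+J'_e)\,d_e .$$
Here $u$ and $d$ are computed with the couplings $J$.

*Proof.* Let $V=D\times[-M,M]$ with $M$ large. Write $v=v_1+v_2$, where $v_1$ is the restriction of $v$ to edges meeting $V$. Let $F_V^\tau$ be the free energy in $V$ with boundary condition $\tau$, or the minimal energy if $\beta=\infty$. Put $\Phi(\tau)=F^\tau_V(J')-F_V^\tau(J)$. We claim that
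$$F(J')-F(J)\le\mu^K(v_2(\omega))+\mu^K(\Phi),\qquad \mu^0(\Phi)\le\mu^0(v_1(\omega)). \tag{4}$$

For $\beta<\infty$, conditioning on the spins outside $V$ gives
$$F(J')-F(J)=-\beta^{-1}\log\mu^K\big(e^{-\beta(v_2(\omega)+\Phi)}\big).$$
Also $\Phi(\tau)=-\beta^{-1}\log\mu_V^\tau(e^{-\beta v_1(\omega)})$. Both parts of (4) now follow from Jensen's inequality.

For $\beta=\infty$, the first part follows by keeping the $\mu^K$ ground state outside $V$ and optimizing inside. The second follows by using the $\mu^0$ ground state as a competitor in $V$.

Changing a boundary spin changes $F_V^\tau$ by at most the sum of the couplings joining it to $V$. The monotone coupling therefore gives
$$\mu^K(\Phi)-\mu^0(\Phi)\le\sum_{e\text{ leaving }V}(J_e+J_e')\,d_e.$$
The top and bottom of $V$ contribute $o(1)$ as $M\to\infty$. Under (Z) this is because $d$ has finite support in the cylinder. Under (P) it is because $d$ is summable there and $J$ is bounded.

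Finally, an edge that meets $V$ but is based outside $D\times\mathbb Z$ lies in $\partial D\times\mathbb Z$. For such an edge, replacing $v_eu_e^0$ by $v_eu_e^K$ costs at most $(J_e+J_e')d_e$. ∎

## 4. Planting a curve in the disorder

For large $L$, set
$$N=\lfloor\tfrac12\log_4L\rfloor,\quad s=\lceil\sqrt N\rceil,\quad w_k=4^k\Big\lceil\frac{L}{4^{N+1}s}\Big\rceil,\quad \ell_k=4sw_k,\quad\ell=\ell_N .$$
Then $L\le\ell\le2L$ and $w_0\ge\sqrt L/(4s)$. Regard $\Lambda$ as a subset of the torus $\mathbb T=(\mathbb Z/\ell\mathbb Z)^2$. We describe subsets of $\mathbb T$ in the coordinates $[0,\ell)\times[-\ell/2,\ell/2)$.

Let $\Theta(u)=\min\{4u,1,4(1-u)\}$. Take independent fair signs $\alpha_{k,j}$ for $1\le k\le N$ and $0\le j<4^{N-k}$, and define
$$\gamma_k(u)=\alpha_{k,j}\,w_k\,\Theta(u/\ell_k-j)\qquad\text{for }j\ell_k\le u\le(j+1)\ell_k .$$
Each $\gamma_k$ is $(1/s)$-Lipschitz. Write $\gamma_{>k}=\sum_{i>k}\gamma_i$ and $\gamma=\gamma_{>0}$, and let $D_0=\{x:x_2<\gamma(x_1)\}$.

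The *core* of level $k$ with sign $\alpha_{k,j}$ is
$$R_{k,j}=\Big\{x:\ j+\tfrac14\le\frac{x_1}{\ell_k}<j+\tfrac34,\ \ -\frac{w_k}2\le x_2-\gamma_{>k}(x_1)<\frac{w_k}2\Big\}.$$
Finally, translate $D_0$ and all cores by an independent uniform $t\in\mathbb T$, and put $D=(D_0+t)\cap\Lambda$. We call $(\alpha,t)$ the *pattern*.

**Lemma 5.**

(a) The cores are disjoint. A core lies in $D_0+t$ if its sign is $+$, and in the complement if its sign is $-$.

(b) Before translation, a core depends only on the signs of higher levels. In particular, its shape, its sign and $t$ are independent.

(c) $\mathbb E|\partial D|\le12L$.

(d) $|R_{k,j}|=2sw_k^2$. For every $k$, $\sum_j|R_{k,j}|^{1/2}=W:=\ell/\sqrt{8s}$. Hence $NW\ge cN^{3/4}L$.

*Proof.* Parts (b) and (d) follow from the definitions.

For (a), the points of $R_{k,j}$ are at vertical distance at least $w_k/2$ from the graph of $\gamma_{>k-1}$. They lie below it exactly when $\alpha_{k,j}=+$. The graph of $\gamma$ and all cores of lower level are within vertical distance $\sum_{i<k}w_i<w_k/3$ of that graph.

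For (c), when $u$ is an integer, $\gamma(u+1)-\gamma(u)$ is a sum of $N$ independent centred terms bounded by $1/s$. Its mean absolute value is therefore at most $1$. So the boundary of $D_0$ in $\mathbb T$ has mean size at most $4\ell$. Intersecting with $\Lambda$ adds at most $4L$ edges. ∎

Now let $(X_x)_{x\in\mathbb T}$ be i.i.d. random vectors, independent of the pattern. Suppose that for each possible core $R$ we have Markov kernels $P_R^+$ and $P_R^-$ acting on $(X_x)_{x\in R}$, and that $\frac12(P_R^++P_R^-)$ preserves the product law. Given the pattern, apply independently in each core the kernel indicated by its sign. Call the result $X'$.

**Lemma 6.** $X'$ has the same law as $X$.

*Proof.* Condition on $t$ and on the signs of all levels above $1$. All cores are then fixed and disjoint, while the level-$1$ signs are still independent and fair. After averaging over those signs, each level-$1$ core receives a law-preserving kernel. So omitting the level-$1$ updates does not change the law of $X'$. Once they are omitted, the same argument removes level $2$, and so on. ∎

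In the applications, sites of $\mathbb T\setminus\Lambda$ carry independent dummy variables that play no role in the model.

## 5. Proof of Theorem 1 at zero temperature

Fix $\varepsilon\in(0,1)$ and let $r=|I|$. Constants in this section depend on $\varepsilon$ and $\nu$. Take $\kappa$ from Lemma 3(b), and choose $\theta$ with $\nu([0,\theta])=\kappa$. Call a coupling *light* if it is at most $\theta$, and *heavy* otherwise. Put
$$b_-=\theta-\mathbb E[J_e\mid J_e\le\theta]>0,\qquad b_+=\mathbb E[J_e\mid J_e>\theta]<\infty .$$

Let $q_x$ be the probability that $\Gamma$ contains a heavy edge of $E_{x,I}$. We will prove that
$$\sum_{x\in\Lambda}q_x\ge3\varepsilon L^2\quad\Longrightarrow\quad r\ge c\sqrt N. \tag{5}$$
Together with Lemma 3(b), this gives the theorem with $4\varepsilon$ in place of $\varepsilon$.

**The kernels.** Take $X_x=(J_e)_{e\in E_{x,I}}$. A core $R$ carries $n=3r|R|$ couplings. Let $Z$ be the number of light ones, and let $\pi$ be its binomial mass function. Put $m=\lceil\sqrt n\rceil$ and
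$$\tilde\pi(i)=\pi(i)\,\mathbf 1\{|i-\kappa n|\le(\varepsilon^{-1/2}+1)m\}.$$
The kernel $P_R^\pm$ acts with probability $\min\{\tilde\pi(Z),\tilde\pi(Z\pm m)\}/\pi(Z)$, and otherwise does nothing. When it acts:

- $P_R^+$ chooses $m$ heavy couplings uniformly and resamples them from $\nu$ conditioned to be light.
- $P_R^-$ chooses $m$ light couplings uniformly and resamples them from $\nu$ conditioned to be heavy.

Under the averaged kernel, $Z$ satisfies detailed balance with respect to $\pi$. Each move takes the product law conditioned on the old count to the product law conditioned on the new count. So Lemma 6 applies, and the resulting couplings $J'=J+v$ have the law of $J$.

For large $L$, every $n$ is large. The support of $\tilde\pi$ then lies above $\kappa n/2$. By the de Moivre–Laplace theorem, any two values of $\pi$ on this support have ratio at least $c_1=c_1(\kappa,\varepsilon)>0$. Conditionally on $J$ and the pattern, we obtain the following.

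- In a core of sign $-$, each $v_e$ has mean at most $2b_+m/(\kappa n)$.
- In a core of sign $+$, all $v_e$ are nonpositive. If moreover $|Z-\kappa n|\le\varepsilon^{-1/2}m$, then for each heavy edge $v_e$ has mean at most $-c_1b_-m/n$.

By Chebyshev's inequality, the condition on $Z$ fails with probability at most $\varepsilon$.

**The comparison.** Fix an integer $T\ge2b_+C_*/(\kappa c_1b_-\varepsilon)$, and choose $K\le Tr$ as in (2). Vertical translation invariance gives
$$\sum_{e\in E_I}\mathbb Eu_e^K\le C_*L^2/T.$$

Take expectations in Lemma 4. The left side has mean zero, by Lemma 6. The pattern is independent of $J$, and the conditional mean of $J'_e$ is at most $J_e+b_+$. So (3) and Lemma 5(c) bound the mean of the boundary term by $CKL$.

Given its position, a core $R$ contributes to the mean of the other two terms at most
$$\frac m{2n}\sum_{x\in R\cap\Lambda}\Big(\frac{2b_+}\kappa\sum_{e\in E_{x,I}}\mathbb Eu^K_e-c_1b_-(q_x-\varepsilon)\Big).$$
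Each $x$ belongs to $R$ with probability $|R|/\ell^2$. Under the hypothesis of (5), the mean contribution of $R$ is therefore at most
$$-\frac{m|R|}{2n}\cdot\frac{c_1b_-\varepsilon L^2}{\ell^2}\le-c\sqrt{|R|/r}.$$
Summing over cores with Lemma 5(d) yields
$$0\le-c\,r^{-1/2}N^{3/4}L+CTrL .$$
Thus $r^{3/2}\ge cN^{3/4}$, which is (5). ∎

## 6. A criterion for Gaussian disorder

Let $\zeta=(\zeta_x)_{x\in\Lambda}$ be i.i.d. standard Gaussians. Let $F$, $A_x$, $B_x$ and $\mathcal E_D$ be integrable functions of $\zeta$ and of further independent randomness, which we suppress from the notation.

**Proposition 7.** Let $L$ be large and let $1\le m\le L^{1/5}$ be an integer. Suppose that:

1. Almost surely, for all $D\subset\Lambda$ and $v\in[-1,1]^\Lambda$,
$$F(\zeta+v)-F(\zeta)\le\sum_{x\in D}v_xB_x+\sum_{x\in\Lambda\setminus D}v_xA_x+U\sum_xv_x^2+\mathcal E_D .$$
2. $\mathbb E\mathcal E_D\le U(|\partial D|+L)$ for every deterministic $D$.
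3. $|A_x|,|B_x|\le M$, and the averages of $A$ and of $B$ over any $m\times m$ square in $\Lambda$ have standard deviation at most $\Sigma$.

Then, with an absolute constant $C$,
$$\frac1{L^2}\sum_{x\in\Lambda}\mathbb E(B_x-A_x)\le C\big(UN^{-3/4}+\Sigma N^{-1/2}+ML^{-1/10}\big).$$

*Proof.* Extend $A$ and $B$ by zero to $\mathbb T$, and write $A_R,B_R$ for their averages over $R$. Let
$$\xi_R=|R|^{-1/2}\sum_{x\in R}\zeta_x,\qquad\psi(u)=\min\{1,e^{-u-1/2}\}.$$
Let $P_R^-$ add $|R|^{-1/2}$ to every coordinate in $R$ with probability $\psi(\xi_R)$. Let $P_R^+$ subtract this amount with probability $\psi(-\xi_R)$. Their average is a Metropolis step for the standard Gaussian $\xi_R$, and it fixes the orthogonal coordinates. So Lemma 6 applies.

There are at most $4^N\le L$ cores, so $\sum v_x^2\le L$. Taking expectations in hypothesis 1 gives
$$0\le\tfrac12\sum_R|R|^{1/2}\,\mathbb E\big[\psi(\xi_R)A_R-\psi(-\xi_R)B_R\big]+14UL. \tag{6}$$

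Let $\tilde A_x$ be the average of $A$ over $x+\{0,\dots,m-1\}^2$, and define $\tilde B$ likewise. The function $\gamma_{>k}$ is $s$-Lipschitz. Hence, for $|y|_\infty\le m$,
$$\frac{|R\,\triangle\,(R+y)|}{|R|}\le \frac{Csm}{w_0}\le CL^{-1/10}.$$
Replacing $A,B$ by $\tilde A,\tilde B$ in (6) thus costs at most $CMNWL^{-1/10}$.

Write $\psi(\xi_R)=\bar\psi+\chi_R$, where $\bar\psi>0$ is the Gaussian mean of $\psi$. Decompose $\psi(-\xi_R)$ in the same way. The constant parts contribute to (6) exactly
$$\tfrac12\bar\psi\,NW\ell^{-2}\sum_x\mathbb E(A_x-B_x).$$

For the centred part, fix the signs and average over $t$. With $R$ now running over the untranslated cores, the sum involving $\tilde A$ becomes
$$\frac1{2\ell^2}\sum_{x\in\mathbb T}\mathbb E[\tilde A_xZ_x],\qquad Z_x=\sum_R|R|^{-1/2}\sum_{y\in R}\chi_{R+x-y}.$$
In $Z_x$, the coefficients belonging to each level sum to $W$.

If $R,R'$ are any translates of cores of levels $k,k'$, then
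$$\operatorname{Corr}(\xi_R,\xi_{R'})=\frac{|R\cap R'|}{\sqrt{|R||R'|}}\le4^{-|k-k'|}.$$
Expanding $\psi$ in Hermite polynomials gives $|\mathbb E\chi_R\chi_{R'}|\le4^{-|k-k'|}$. Therefore $\mathbb EZ_x=0$ and $\mathbb EZ_x^2\le2NW^2$.

The standard deviation of $\tilde A_x$ is at most $\Sigma$, except for a fraction $Cm/L$ of sites near $\partial\Lambda$, where it is at most $M$. By Cauchy–Schwarz, the centred part is at most $C\sqrt N\,W(\Sigma+Mm/L)$ in absolute value. The same bound holds for $\tilde B$. Dividing (6) by $NW\ge cN^{3/4}L$ completes the proof. ∎

## 7. Proof of Theorem 1 at positive temperature

Let $\mu^+$ be the measure in the cylinder with plus boundary condition. For $e\in E$, put
$$u_e^+=\mu^+(e\in\omega),\qquad p_e=u_e^0-u_e^+,\qquad \pi_e=\mu^0(e\in\Gamma).$$
We first show that the excess $p_e$ detects the interface.

**Lemma 8.** If $\beta_0$ is large enough, then $0\le p_e\le\pi_e$, and
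$$P_r:=\sup_{|I|=r}\sum_{e\in E_I}\mathbb E\pi_e\le2\sup_{|I|=r}\sum_{e\in E_I}\mathbb Ep_e+10Lr .$$

*Proof.* Griffiths' inequality gives $p_e\ge0$.

For $G\in\mathcal G$, let $\bar G$ be the set of edges of $E$ equal or adjacent to an edge of $G\cup\mathcal B$. Multiplication by $\sigma^G$ shows that, given $\Gamma=G$, the set $\omega\setminus G$ is distributed as $\omega$ under $\mu^+(\,\cdot\mid\omega\cap\bar G=\emptyset)$. Let $u_e^G$ be the probability that $e\in\omega$ under this conditioned measure. Then $u_e^0=\pi_e+\mu^0(u_e^\Gamma)$, so
$$\pi_e-p_e=\mu^0(u^+_e-u_e^\Gamma). \tag{7}$$
The conditioning amounts to making the couplings on $\bar G$ infinite. Hence $u_e^G\le u_e^+$ by Griffiths' inequality, and $p_e\le\pi_e$.

For the other direction, sample $\omega$ from $\mu^+$ and, independently, $\omega'$ from the conditioned measure. Let $\mathcal C$ be the component of $e$ in $\omega\cup\omega'$, taken to be empty if $e$ is in neither set. It is finite almost surely.

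On the event $\mathcal C\cap\bar G=\emptyset$, exchanging $\omega$ and $\omega'$ on $\mathcal C$ is a weight-preserving involution. So $u_e^+-u_e^G$ is at most the probability that $\mathcal C$ meets $\bar G$.

A given nonempty value of $\mathcal C$ has probability at most $(3e^{-\beta a})^{|\mathcal C|}$. To see this, specify $\omega\cap\mathcal C$ and $\omega'\cap\mathcal C$, and erase both. Let $k(e,e')$ be the sum of these bounds over all finite connected edge sets in $\mathbb Z^3$ that contain $e$ and contain $e'$ or a neighbour of $e'$. Setting $\pi_{e'}=1$ on $\mathcal B$, we get from (7)
$$\pi_e\le p_e+\sum_{e'\in E\cup\mathcal B}k(e,e')\,\pi_{e'} . \tag{8}$$

Let $k_j$ be the supremum over $e'$ of $\sum_e k(e,e')$, the sum being over edges $e$ whose height is that of $e'$ plus $j$. Counting connected sets gives $\sum_{j\in\mathbb Z}k_j\le\frac12$ when $\beta_0$ is large.

For any interval $I'$ with $|I'|=r$, at most $10Lr$ edges of $E\cup\mathcal B$ have height in $I'$ and lie outside $E_{I'}$. Summing (8) over $E_I$ therefore gives
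$$\sum_{e\in E_I}\mathbb E\pi_e\le\sum_{e\in E_I}\mathbb Ep_e+\tfrac12(P_r+10Lr).$$
Since $P_r<\infty$, the lemma follows. ∎

Now fix $I$ with $|I|=r$ and an integer $T$, and choose $K$ as in (2). Put
$$\zeta_x=(3r)^{-1/2}\sum_{e\in E_{x,I}}g_e,$$
and regard the orthogonal Gaussian coordinates as auxiliary randomness. Adding $v_x$ to $\zeta_x$ adds $v_x/\sqrt{3r}$ to each of these $g_e$. By Taylor's formula,
$$J_e'-J_e\le f'(g_e)\,v_x/\sqrt{3r}+Cv_x^2/r .$$
Lemma 4 and (3) then verify the hypotheses of Proposition 7, with $m=1$, $U=CK$, $M=\Sigma=C\sqrt r$, and
$$B_x=\frac1{\sqrt{3r}}\sum_{e\in E_{x,I}}f'(g_e)u_e^0,\qquad A_x=\frac1{\sqrt{3r}}\sum_{e\in E_{x,I}}f'(g_e)u_e^K,\qquad \mathcal E_D=4b\sum_{e\in\partial D\times\mathbb Z}d_e.$$
Writing $\vartheta=r/\sqrt N$, we conclude that
$$L^{-2}\sum_{e\in E_I}\mathbb E\big[f'(g_e)(u^0_e-u^K_e)\big]\le C(T\vartheta^{3/2}+\vartheta).$$

Vertical translation invariance, the bound $p_e\le\pi_e$ and (2) give
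$$\sum_{e\in E_I}\mathbb E\big[f'(g_e)(u_e^K-u_e^+)\big]=\sum_{e\in E_{I-K}}\mathbb E\big[f'(g_e)p_e\big]\le CL^2/T.$$
Adding the last two estimates,
$$L^{-2}\sum_{e\in E_I}\mathbb E[f'(g_e)p_e]\le C(T^{-1}+T\vartheta^{3/2}+\vartheta).$$

By Lemma 3(b) and $p_e\le\pi_e$, there is $g_*=g_*(\varepsilon,\nu)$ such that the edges with $|g_e|>g_*$ contribute at most $\varepsilon L^2$ to $\sum_e\mathbb Ep_e$. On $[-g_*,g_*]$ the function $f'$ has a positive lower bound. Since $p_e\ge0$,
$$L^{-2}\sum_{e\in E_I}\mathbb Ep_e\le\varepsilon+C_{\varepsilon,\nu}(T^{-1}+T\vartheta^{3/2}+\vartheta).$$
Choose $T$ large and then $\vartheta$ small, so that the right side is at most $2\varepsilon$. Lemma 8 gives $P_r\le5\varepsilon L^2$ for large $L$. This proves Theorem 1, with $5\varepsilon$ in place of $\varepsilon$. ∎

## 8. Proof of Theorem 2

Fix $i$ and let $\zeta_x=\eta_{x,i}$. For a square $Q$, let $M_Q^+$ and $M_Q^-$ be the supremum and infimum over $\tau$ of $|Q|^{-1}\sum_{x\in Q}\mu_Q^\tau(O_{x,i})$. Let $\delta(L)\le2$ be the supremum of $\mathbb E(M_Q^+-M_Q^-)$ over squares of side $L$. It suffices to bound $\delta(L)$ for large $L$.

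Let $\Lambda$ be any such square. Choose Gibbs measures $\mu_+$ and $\mu_-$ in $\Lambda$, depending measurably on $\eta$, that attain $M_\Lambda^+$ and $M_\Lambda^-$ to within $1/L$. For $\beta<\infty$ this is possible because Gibbs expectations are Lipschitz in $\eta$, uniformly in $\tau$. For $\beta=\infty$ and a finite spin space, there are finitely many choices. Put
$$A_x=-\lambda\mu_+(O_{x,i}),\qquad B_x=-\lambda\mu_-(O_{x,i}).$$
We check the hypotheses of Proposition 7.

**Hypotheses 1 and 2.** Let $F_V$ be the free energy in $V$ that keeps only the terms whose ball of radius $\varrho$ lies in $V$. Let $F_V^\tau$ be the usual free energy with boundary condition $\tau$. Set
$$\mathcal R_D=\sum_x(1+\lambda+\lambda|\eta_x|_1),$$
where the sum is over those $x$ whose ball contains an edge of $\partial D\cup\partial\Lambda$.

Let $V$ be $D$ or $\Lambda\setminus D$. At both fields $\zeta$ and $\zeta+v$,
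$$|F_\Lambda-F_D-F_{\Lambda\setminus D}|\le\mathcal R_D,\qquad|F_V-F_V^\tau|\le\mathcal R_D .$$
Since $F_V^\tau$ is concave in $\zeta$, for every $\tau$ we have
$$F_V(\zeta+v)-F_V(\zeta)\le-\lambda\sum_{x\in V}v_x\,\mu_V^\tau(O_{x,i})+3\mathcal R_D .$$
Average $\tau$ over $\mu_-$ when $V=D$, and over $\mu_+$ when $V=\Lambda\setminus D$. The Gibbs property gives hypotheses 1 and 2 with $F=F_\Lambda$, $\mathcal E_D=8\mathcal R_D$ and $U=C(1+\lambda)$. At $\beta=\infty$, use instead that a ground state in $\Lambda$ is a ground state in each subset.

**Hypothesis 3.** Take $n=\lfloor L^{1/10}\rfloor$ and $m=n^2$. Split a square of side $m$ in $\Lambda$ into $n^2$ squares $Q$ of side $n$. Let $X^\pm$ be the average of the $M_Q^\pm$. These are bounded variables, each independent of all but boundedly many of the others. So $X^\pm$ has standard deviation at most $C/n$.

By the Gibbs property, the average of $\mu_\pm(O_{x,i})$ over the square of side $m$ lies in $[X^-,X^+]$. Its standard deviation is thus at most $\delta(n)+C/n$. We may take $M=\lambda$ and $\Sigma=\lambda(\delta(n)+C/n)$.

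**Conclusion.** Proposition 7 yields
$$\delta(L)\le C(1+\lambda^{-1})(\log L)^{-3/4}+C(\log L)^{-1/2}\,\delta(\lfloor L^{1/10}\rfloor).$$
Using $\delta\le2$ on the right gives $\delta(L)\le C(1+\lambda^{-1})(\log L)^{-1/2}$. Substituting this bound on the right gives Theorem 2. ∎
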